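\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mt}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\Dm}{\mathcal{D}}
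\newcommand{\Fm}{\mathcal{F}}
\newcommand{\Wm}{\mathcal{W}}
\newcommand{\Xm}{\mathcal{X}}
\newcommand{\Db}{\mathrm{D}^b}

\begin{document}

\title[The Bondal--Orlov conjecture in complexity one]{The Bondal--Orlov conjecture in complexity one and for complete intersection Cox rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Y$ be a normal quasiprojective variety with a torus action of complexity one. We prove that all projective crepant resolutions of $Y$ have equivalent derived categories, as conjectured by Bondal and Orlov, and that this category embeds into the derived category of every equivariant projective resolution. The corresponding statement holds for the smooth minimal models of any smooth variety whose Cox ring is a complete intersection. As an application, we obtain the derived McKay correspondence for all finite subgroups of $\SL(n)$ contained in $\GL(2)\times(\C^*)^{n-2}$.
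\end{abstract}

\maketitle

\section*{Introduction}

All varieties are irreducible and defined over $\C$. We write $\Db(X)$ for the bounded derived category of coherent sheaves on $X$, and $\Db_H(X)$ for its equivariant version.

Bondal and Orlov conjectured that any two crepant resolutions of a variety have equivalent derived categories, and that a flip $X\dashrightarrow X'$ of smooth varieties gives a fully faithful functor $\Db(X')\to\Db(X)$ (cf.~\cite{bo95,bo02}). Kawamata extended the conjecture to $K$-equivalences and to orbifolds (cf.~\cite{ka02,ka05}). In this form it contains the derived McKay correspondence.

The conjecture on crepant resolutions was proved by Bridgeland in dimension three (cf.~\cite{br}), and by Kaledin for symplectic resolutions, locally over the base (cf.~\cite{kal}). Kawamata treated toric and toroidal flips and flops in every dimension (cf.~\cite{ka05}). The toric case can also be deduced from the behavior of derived categories under variation of GIT quotients (cf.~\cite{se,hl15,bfk}), because the Cox ring of a toric variety is a polynomial ring.

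This paper settles the conjecture for projective resolutions in the next case, that of an effective action of a torus $T$ with $\dim T=\dim X-1$. Such an action is said to have \emph{complexity one}. These varieties are not toroidal in general. By a theorem of Hausen and S\"u\ss, the Cox ring of a complete rational one is defined by trinomials (cf.~\cite{hs}), and it is usually singular. Our method applies to every Cox ring which is a complete intersection, with no condition on its singularities or on the degrees of its relations.

We fix some terminology. An \emph{abelian orbifold} is a stack $\Xm'=[V/A]$, where $V$ is a smooth variety and $A$ is a diagonalizable group which acts with finite stabilizers, acts freely outside a closed subset of codimension at least two, and admits a good geometric quotient $\rho:V\to X'$. The variety $X'$ is then normal and $\Q$-factorial. Smooth varieties are the case $A=1$.

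Let $\pi:X\to Y$ be a projective morphism from a smooth variety to a quasiprojective variety. A \emph{model} of $X$ over $Y$ is an abelian orbifold $\Xm'$ with $X'$ projective over $Y$, together with a birational map $\varphi:X\dashrightarrow X'$ over $Y$ whose inverse contracts no divisor. We call the model \emph{minimal} if $K_{X'}$ is nef over $Y$ and $K_X-\varphi^*K_{X'}$ is effective. Every smooth variety $X'$ which is projective over $Y$, is birational to $X$ over $Y$, and has $K_{X'}$ nef over $Y$ is a minimal model (cf.~Remark~\ref{rem-neg}).

\begin{mt}
Let $X\to Y$ be a projective morphism from a smooth variety to a quasiprojective variety. Assume one of the following.
\begin{enumerate}
\item[(a)] The group $\Cl(X)$ is finitely generated, $\Gamma(X,\Om_X^*)=\C^*$, and the Cox ring of $X$ is the quotient of a $\Cl(X)$-graded polynomial ring in finitely many variables by a homogeneous regular sequence.
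\item[(b)] The variety $X$ has a torus action of complexity one.
\end{enumerate}
Then for any two minimal models $\Xm'$ and $\Xm''$ of $X$ over $Y$ there is an exact equivalence
\begin{align*}
\Db(\Xm')\cong\Db(\Xm'')\text{,}
\end{align*}
and there is a fully faithful exact functor $\Db(\Xm')\to\Db(X)$.
\end{mt}

In particular, under either assumption a flop from $X$ to a smooth variety gives an equivalence, and a flip gives an embedding. When $Y$ is a point, we find that a Calabi--Yau manifold satisfying (a) is derived equivalent to every projective Calabi--Yau manifold birational to it. We single out two further consequences.

\begin{corA}
Let $Y$ be a normal quasiprojective variety with a torus action of complexity one. Then all projective crepant resolutions of $Y$ are derived equivalent. Their derived category embeds into that of every equivariant projective resolution of $Y$.
\end{corA}

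\begin{corB}
Let $\Gamma\subseteq\SL(n)$ be a finite group contained in $\GL(2)\times(\C^*)^{n-2}$. Then $\Db(X'')\cong\Db_\Gamma(\C^n)$ for every projective crepant resolution $X''\to\C^n/\Gamma$.
\end{corB}

We do not prove the conjecture for arbitrary varieties. We also do not treat $K$-equivalent varieties unless they are minimal over a common base.

The difficulty is that a chain of flops between two crepant resolutions may pass through singular varieties, whose derived categories are not equivalent to the given ones. We add one variable for each relation of the Cox ring and work with the resulting Landau--Ginzburg model. Its total space is smooth, so the theorem of Ballard, Favero and Katzarkov compares all of its phases. A phase may have critical points which do not lie over the semistable locus of the original variety, so it need not compute the derived category of the corresponding model. The new point is that these critical points do not have to be excluded. If the model is smooth, they split off as a direct factor of the category, and the wall-crossing functors carry the remaining factor for one smooth model into that for the other.

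Section~\ref{one} contains this argument for an arbitrary complete intersection with a torus action. In Section~\ref{two} we apply it to Cox rings and prove case (a). Case (b) and Corollary~A are proved in Section~\ref{three}. Section~\ref{four} contains examples and the proof of Corollary~B. In Section~\ref{five} we relate the argument to earlier results on variation of GIT quotients.

\section{The phases of a complete intersection}
\label{one}

Let $H$ be a torus with character lattice $\Lambda$. A function $f$ has weight $\mu\in\Lambda$ if $f(h\cdot z)=\mu(h)f(z)$. We call a quasiprojective $H$-variety $N$ \emph{relatively affine} if it has an $H$-invariant affine morphism to some variety. The closure of each orbit $H\cdot z$ is then affine. The weights of its coordinate ring generate the \emph{orbit cone} $\omega(z)\subseteq\Lambda_\Q$. For $\theta\in\Lambda_\Q$ we set
\begin{align*}
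N^\theta\coloneqq\{z\in N;\ \theta\in\omega(z)\}\text{.}
\end{align*}
These notions do not depend on the affine morphism, and they are compatible with passing to closed invariant subvarieties.

\begin{remark}
\label{rem-cones}
Locally over the base, $N$ is a closed invariant subvariety of a representation, and $\omega(z)$ is generated by the weights of the coordinates which do not vanish at $z$. Hence there are only finitely many orbit cones, and $N^\theta$ is open. For a one-parameter subgroup $\lambda$, the limit $z_0=\lim_{t\to0}\lambda(t)\cdot z$ exists if and only if $\lambda\ge0$ on $\omega(z)$. The points with this property form a closed subset, $z\mapsto z_0$ is a morphism on it, and $\omega(z_0)=\omega(z)\cap\lambda^\perp$.
\end{remark}

For the rest of this section, $U$ is a smooth relatively affine $H$-variety, $E$ is an equivariant vector bundle on $U$, and $s$ is an invariant section whose zero scheme $Z$ is a variety of codimension $\rk E$. We then call $Z$ an \emph{equivariant complete intersection}. The case $E=0$ is allowed. We assume that the dualizing sheaf $\omega_Z=(\omega_U\otimes\det E)|_Z$ has a nowhere vanishing section $\Omega$ with
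\begin{align}
\label{eq-kappa}
h^*\Omega=\kappa(h)^{-1}\,\Omega\qquad\text{for all }h\in H\text{,}
\end{align}
where $\kappa\in\Lambda$. For instance, if $Z$ is an affine space, then $-\kappa$ is the sum of the weights of the coordinates.

From now on, $N$ denotes the total space of $E^\vee$, and we define
\begin{align*}
W:N\to\C\text{,}\qquad W(x,p)\coloneqq\langle p,s(x)\rangle\text{.}
\end{align*}
The $H$-variety $N$ is smooth and relatively affine, and it contains $U$ as the zero section. The group $G\coloneqq H\times\C^*$ acts on $N$, the second factor by scaling the fibers. The weight of $W$ is the projection $\chi:G\to\C^*$. The critical locus of $W$ is the closed $G$-invariant subset
\begin{align}
\label{eq-crit}
\Crit(W)=\{(x,p);\ x\in Z,\ p\circ ds_x=0\}\text{.}
\end{align}

We choose finitely many linear hyperplanes in $\Lambda_\Q$, called \emph{walls}, such that every orbit cone of $N$ is an intersection of closed half-spaces bounded by walls. The open cones into which they divide $\Lambda_\Q$ are called \emph{chambers}. An orbit cone which meets a chamber $C$ contains it. We may therefore write $N^C$, $U^C$, $Z^C$ for $N^\theta$, $U^\theta$, $Z^\theta$ with $\theta\in C$. The sets $N^C$ are called the \emph{phases}.

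\begin{theorem}
\label{th-git}
Let $C$ and $C'$ be chambers such that $Z^C$ and $Z^{C'}$ are nonempty and smooth. If $\kappa\in\overline{C'}$, there is a fully faithful exact functor
\begin{align*}
\Db_H(Z^{C'})\to\Db_H(Z^C)\text{.}
\end{align*}
If moreover $\kappa\in\overline{C}$, this functor is an equivalence.
\end{theorem}

The proof occupies the rest of this section. For a $G$-invariant open subset $O\subseteq N$, we denote by $\Dm(O)$ the idempotent completion of the derived category of $G$-equivariant coherent factorizations of $W$ on $O$ (cf.~\cite[Section~2]{bfk}). Recall that a factorization consists of coherent sheaves and maps $\Fm_0\to\Fm_1\to\Fm_0\otimes\chi$, both denoted by $d$, with $d^2=W$. In the derived category every factorization is isomorphic to a locally free one. Morphisms between locally free factorizations are computed by the $G$-invariant part of the \v{C}ech complex of their $\mathcal{H}om$ complex, for any finite invariant affine cover (cf.~also \cite[Section~2]{sh}).

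We use two known theorems. The first is due to Isik and Shipman (cf.~\cite{is,sh}), and in the equivariant form to Hirano.

\begin{theorem}[{cf.~\cite[Proposition~4.8]{hi}}]
\label{th-kn}
Let $U_0\subseteq U$ be an $H$-invariant open subset with preimage $N|_{U_0}$ in $N$. Pullback to $N|_{Z\cap U_0}$ followed by pushforward defines an equivalence
\begin{align*}
\Db_H(Z\cap U_0)\cong\Dm(N|_{U_0})\text{.}
\end{align*}
\end{theorem}

By its definition, this equivalence commutes with restriction to smaller open subsets of $U$. The second theorem is the case of a torus in the wall-crossing theorem of Ballard, Favero and Katzarkov.

\begin{theorem}[{cf.~\cite[Theorem~3.5.2 and its proof]{bfk}}]
\label{th-win}
Let $O\subseteq N$ be a $G$-invariant open subset, $\lambda$ a one-parameter subgroup of $H$, and $F$ a connected component of its fixed locus in $O$. Assume that the sets
\begin{align*}
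S^\pm\coloneqq\Big\{z\in O;\ \lim_{t\to0}\lambda(t)^{\pm1}\cdot z\in F\Big\}
\end{align*}
are closed in $O$, and that the sum $m$ of the weights of $\lambda$ on $T_zO$ for $z\in F$ is nonnegative. Then there are full triangulated subcategories $\Wm'\subseteq\Wm\subseteq\Dm(O)$, equal if $m=0$, such that the restriction functors
\begin{align*}
\Wm'\to\Dm(O\setminus S^+)\qquad\text{and}\qquad\Wm\to\Dm(O\setminus S^-)
\end{align*}
are equivalences.
\end{theorem}

We also need the fact that factorizations only depend on a neighborhood of the critical locus.

\begin{lemma}
\label{le-local}
Let $O_1,O_2\subseteq O\subseteq N$ be $G$-invariant open subsets such that every critical point of $W$ in $O$ lies in exactly one of $O_1$ and $O_2$. Then restriction is an equivalence
\begin{align*}
\Dm(O)\cong\Dm(O_1)\times\Dm(O_2)\text{.}
\end{align*}
\end{lemma}

\begin{proof}
Consider a locally free factorization, a local trivialization of it, and a vector field $\partial$. Differentiating $d^2=W$ gives $\partial(d)\,d+d\,\partial(d)=\partial W$. Hence the $\mathcal{H}om$ complex of two locally free factorizations is exact outside $\Crit(W)$. The Mayer--Vietoris sequences for the cover of $O$ by $O_1$, $O_2$ and $O\setminus\Crit(W)$ now show that the restriction functor is fully faithful.

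Let $\Fm$ be a coherent factorization on $O_1$, and let $j:O_1\to O$ be the inclusion. We choose coherent equivariant subsheaves $\Fm'_i\subseteq j_*\Fm_i$ which extend $\Fm_i$. Then $\Fm'+d\Fm'$ is a coherent factorization on $O$ which extends $\Fm$. Therefore $(\Fm,0)$ is a direct summand of an object in the image. The same argument applies to $O_2$. As $\Dm(O)$ is idempotent complete, the functor is essentially surjective.
\end{proof}

For chambers $C$ and $C'$ we set
\begin{align*}
U^\circ\coloneqq U^C\cap U^{C'}\qquad\text{and}\qquad N^\circ\coloneqq N|_{U^\circ}\text{.}
\end{align*}
We have $\omega(x)\subseteq\omega(x,p)$ for all $(x,p)\in N$, hence $N^\circ\subseteq N^C\cap N^{C'}$.

\begin{prop}
\label{prop-phases}
If $\kappa\in\overline{C'}$, there is a fully faithful exact functor
\begin{align*}
\Phi:\Dm(N^{C'})\to\Dm(N^C)
\end{align*}
which commutes with restriction to $N^\circ$ up to isomorphism of functors. If moreover $\kappa\in\overline{C}$, then $\Phi$ is an equivalence.
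\end{prop}

\begin{proof}
We join $C$ to $C'$ by a line segment no point of which lies on two walls. Since orbit cones are convex, $N^\circ$ is contained in the phase of every chamber met by the segment. It therefore suffices to construct the functor for each crossing separately.

Let the segment pass from the chamber $C_+$ to the chamber $C_-$ at the point $\theta_0$. We write the wall as $\lambda^\perp$ with $\lambda>0$ on $C_+$. The segment meets this wall only once, so $\lambda>0$ on $C$ and $\lambda<0$ on $C'$. This yields
\begin{align}
\label{eq-sign}
\langle\lambda,\kappa\rangle\le0\text{,}\qquad\text{with equality if }\kappa\in\overline{C}\text{.}
\end{align}

We set $O\coloneqq N^{\theta_0}$ and $S^\pm\coloneqq\{z\in O;\ \pm\lambda\ge0\text{ on }\omega(z)\}$. For $z\in O$, the cone $\omega(z)$ coincides near $\theta_0$ with $\Lambda_\Q$, with one of the two half-spaces bounded by $\lambda^\perp$, or with $\lambda^\perp$. Consequently,
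\begin{align*}
N^{C_+}=O\setminus S^-\qquad\text{and}\qquad N^{C_-}=O\setminus S^+\text{.}
\end{align*}
By Remark~\ref{rem-cones}, the sets $S^\pm$ are closed in $O$, and the limits of their points under $\lambda^{\pm1}$ lie in $O$. Let $F_1,\ldots,F_k$ be the connected components of the fixed locus of $\lambda$ in $O$. Then $S^\pm$ is the disjoint union of the closed $G$-invariant subsets $S_j^\pm$ of points with limit in $F_j$. A point of $S^+\cap S^-$ is fixed by $\lambda$, so the sets $S_j^+\cup S_j^-$ are pairwise disjoint. We define
\begin{align*}
O_j\coloneqq O\setminus\big(S_1^-\cup\ldots\cup S_{j-1}^-\cup S_{j+1}^+\cup\ldots\cup S_k^+\big)\text{.}
\end{align*}
For each $j$ we will construct a functor $\Dm(O_j\setminus S_j^+)\to\Dm(O_j\setminus S_j^-)$. The composition of these functors goes from $\Dm(N^{C_-})$ to $\Dm(N^{C_+})$.

First suppose that $F_j$ contains no critical point. As $\Crit(W)$ is closed and invariant, neither do $S_j^+$ and $S_j^-$. By Lemma~\ref{le-local}, with one of the two open subsets empty, restriction identifies both categories with $\Dm(O_j)$.

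Now suppose that $F_j$ contains a critical point $(x,p)$. Then $x$ is a point of $Z$ fixed by $\lambda$. The line
\begin{align*}
\det T_{(x,p)}N=\det T_xU\otimes\det E_x^\vee
\end{align*}
is dual to the fiber of $\omega_Z$ at $x$. By \eqref{eq-kappa}, its weight is $m=-\langle\lambda,\kappa\rangle$. By \eqref{eq-sign}, Theorem~\ref{th-win} applies and gives the fully faithful functor
\begin{align*}
\Dm(O_j\setminus S_j^+)\cong\Wm'\subseteq\Wm\cong\Dm(O_j\setminus S_j^-)\text{,}
\end{align*}
which is an equivalence if $\kappa\in\overline{C}$.

In both cases the functor lifts an object to $O_j$ and then restricts it. Hence it commutes with restriction to $N^\circ$.
\end{proof}

\begin{prop}
\label{prop-split}
If $Z^C$ is smooth, restriction induces an equivalence
\begin{align*}
\Dm(N^C)\cong\Dm(N|_{U^C})\times\Dm(N^C\setminus Z)\cong\Db_H(Z^C)\times\Dm(N^C\setminus Z)\text{.}
\end{align*}
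\end{prop}

\begin{proof}
The set $Z$ is closed in $N$, and $Z\cap N^C=Z^C$. The map $ds_x$ is surjective for $x\in Z^C$, because the zero scheme of $s$ is smooth of codimension $\rk E$ at $x$. By \eqref{eq-crit}, the critical points in $N|_{U^C}$ are therefore exactly the points of $Z^C$. Thus every critical point in $N^C$ lies in exactly one of the open subsets $N|_{U^C}$ and $N^C\setminus Z$. We conclude by Lemma~\ref{le-local} and Theorem~\ref{th-kn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-git}]
By Proposition~\ref{prop-split}, we may regard $\Db_H(Z^{C'})$ and $\Db_H(Z^C)$ as the first factors of $\Dm(N^{C'})$ and $\Dm(N^C)$. Restriction to $N^\circ$ annihilates the second factors. On the first factors it is the usual restriction to $Z^\circ\coloneqq Z^C\cap Z^{C'}$. This open subset is dense, since $Z$ is irreducible.

Let $\Phi$ be the functor of Proposition~\ref{prop-phases}, and let $\Fm$ be an equivariant vector bundle on $Z^{C'}$. We write $\Phi(\Fm)=\Fm'\oplus\Fm''$ according to the two factors of $\Dm(N^C)$. As $\Phi$ is full, the projection onto $\Fm''$ is of the form $\Phi(e)$ for an endomorphism $e$ of $\Fm$. The restriction of $\Phi(e)$ to $N^\circ$ is zero, so $e$ vanishes on $Z^\circ$. Since $\Fm$ is locally free, we obtain $e=0$, and hence $\Fm''=0$.

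The variety $Z^{C'}$ is smooth and quasiprojective, so equivariant vector bundles generate $\Db_H(Z^{C'})$. Therefore $\Phi$ maps $\Db_H(Z^{C'})$ into $\Db_H(Z^C)$, which proves the first assertion. If $\kappa\in\overline{C}$, then $\Phi$ has a quasi-inverse, which also commutes with restriction to $N^\circ$. By the same argument it maps $\Db_H(Z^C)$ into $\Db_H(Z^{C'})$, and the second assertion follows.
\end{proof}

\section{Proof of the Main Theorem in case (a)}
\label{two}

Let $\pi:X\to Y$ be a projective morphism from a smooth variety to a quasiprojective variety. For a model $\Xm'$, the map $\varphi$ is defined in codimension one, so the pullback $\varphi^*$ of $\Q$-divisors makes sense. It preserves principal divisors and effective divisors.

\begin{remark}
\label{rem-neg}
Let $X'$ be smooth, projective over $Y$, and birational to $X$ over $Y$, with $K_{X'}$ nef over $Y$. On a common resolution with maps $u$ to $X$ and $v$ to $X'$, we write the canonical divisor as $u^*K_X+\Delta=v^*K_{X'}+\Delta'$. The divisors $\Delta$ and $\Delta'$ are effective, and their components are exactly the exceptional divisors of $u$ and $v$ respectively. The negativity lemma (cf.~\cite[Lemma~3.39]{km}) gives $\Delta'\ge\Delta$. Hence $X'$ is a minimal model in our sense.
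\end{remark}

For a finitely generated group $\Lambda$ of divisors on $X$ we define
\begin{align*}
R_\Lambda(X)\coloneqq\bigoplus_{D\in\Lambda}\Gamma(X,\Om_X(D))\qquad\text{and}\qquad Z_\Lambda\coloneqq\Spec_Y\bigoplus_{D\in\Lambda}\pi_*\Om_X(D)\text{.}
\end{align*}
The torus $H\coloneqq\Spec\C[\Lambda]$ acts on the integral scheme $Z_\Lambda$. We call $\Lambda$ \emph{good} if $Z_\Lambda$ is an equivariant complete intersection in the sense of Section~\ref{one}. We say that $\Lambda$ \emph{represents} a divisor class if it contains a divisor in this class.

For a model $\Xm'$, let $E_1,\ldots,E_r$ be the prime divisors contracted by $\varphi$. Every $\theta\in\Lambda_\Q$ can be written uniquely as
\begin{align*}
\theta=\varphi^*\varphi_*\theta+\sum_{i=1}^r b_i(\theta)E_i\text{.}
\end{align*}
We denote by $\Theta(\Xm')\subseteq\Lambda_\Q$ the open convex cone of those $\theta$ for which $\varphi_*\theta$ is ample over $Y$ and all $b_i(\theta)$ are positive. The next statement is a relative form of the description of birational models by Hu and Keel (cf.~\cite{hk}).

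\begin{prop}
\label{prop-model}
For every model $\Xm'$ there is a finite set of divisor classes on $X$ with the following property. If $\Lambda$ is good and represents these classes, then $\Theta(\Xm')$ is nonempty, and for every $\theta\in\Theta(\Xm')$ the variety $Z_\Lambda^\theta$ is smooth with
\begin{align*}
[Z_\Lambda^\theta/H]\cong\Xm'\text{.}
\end{align*}
\end{prop}

\begin{proof}
The cone is nonempty as soon as $\Lambda$ represents $\varphi^*L+E_1+\ldots+E_r$ for a Cartier divisor $L$ on $X'$ which is ample over $Y$. Let $\theta\in\Theta(\Xm')$. We claim that
\begin{align}
\label{eq-ss}
Z_\Lambda^\theta=\Spec_{X'}\bigoplus_{D\in\Lambda}\Om_{X'}(\varphi_*D)\text{.}
\end{align}
All the rings involved are subrings of $\C(X)[\Lambda]$, so we may check this when $Y$ is affine. We set $R\coloneqq R_\Lambda(X)$. Then $Z_\Lambda^\theta$ is the union of the sets $\Spec R_f$, where $f$ is a nonzero element of degree $k\theta$ for some $k>0$. For a rational function $f\ne0$ we have
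\begin{align*}
\dv_X(f)+k\theta=\varphi^*\big(\dv_{X'}(f)+k\varphi_*\theta\big)+\sum_{i=1}^r kb_i(\theta)E_i\text{.}
\end{align*}
Hence the left-hand side is effective if and only if $\dv_{X'}(f)+k\varphi_*\theta$ is effective, and in this case its support contains every $E_i$. Let $X_f\subseteq X$ and $X'_f\subseteq X'$ be the complements of the supports of these two divisors. The map $\varphi$ induces a bijection between the prime divisors of $X_f$ and those of $X'_f$, so
\begin{align*}
R_f=\bigoplus_{D\in\Lambda}\Gamma(X_f,\Om_X(D))=\bigoplus_{D\in\Lambda}\Gamma(X'_f,\Om_{X'}(\varphi_*D))\text{.}
\end{align*}
As $\varphi_*\theta$ is ample, the sets $X'_f$ are affine and cover $X'$. This proves \eqref{eq-ss}.

We write $\Xm'=[V/A]$. The quotient map $\rho:V\to X'$ is an $A$-torsor outside subsets of codimension at least two. Thus $\rho^*$ identifies the Weil divisors on $X'$ with the $A$-invariant divisors on $V$. Consider the $H$-torsor
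\begin{align*}
\widehat{V}\coloneqq\Spec_V\bigoplus_{D\in\Lambda}\Om_V(\rho^*\varphi_*D)
\end{align*}
over $V$. It is smooth, and $A$ acts on it with good quotient \eqref{eq-ss}. For each $\psi$ in a finite generating set of the character group of $A$, we choose a nonzero rational function on $V$ of weight $\psi$. Its divisor has the form $\rho^*D_\psi$. We require $\Lambda$ to represent the strict transforms of the $D_\psi$ as well. Then $\widehat{V}$ carries an invertible function of weight $\psi$ for each $\psi$, so $A$ acts freely on $\widehat{V}$. It follows that $\widehat{V}\to Z_\Lambda^\theta$ is an $A$-torsor. Hence $Z_\Lambda^\theta$ is smooth, and $[Z_\Lambda^\theta/H]\cong[\widehat{V}/(A\times H)]\cong[V/A]$.
\end{proof}

\begin{lemma}
\label{le-can}
Assume that $\Lambda$ is good and contains a $\pi$-ample divisor as well as a canonical divisor $\kappa$ of $X$. Then $Z_\Lambda$ satisfies \eqref{eq-kappa}.
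\end{lemma}

\begin{proof}
By \eqref{eq-ss} for the model $X$, the $H$-torsor
\begin{align*}
q:\widehat{X}\coloneqq\Spec_X\bigoplus_{D\in\Lambda}\Om_X(D)\to X
\end{align*}
is an open subset of $Z_\Lambda$. Over an affine open subset of $Y$, the two varieties have the same regular functions. Hence $Z_\Lambda$ is normal, and the complement of $\widehat{X}$ has codimension at least two. We have isomorphisms
\begin{align*}
\omega_{\widehat{X}}\cong q^*\omega_X\cong q^*\Om_X(\kappa)\cong\Om_{\widehat{X}}\text{.}
\end{align*}
The first two are equivariant, while the third sends invariant sections to functions of weight $\kappa$. The form corresponding to the function $1$ therefore has weight $-\kappa$. It extends to a nowhere vanishing section of the line bundle $\omega_{Z_\Lambda}$.
\end{proof}

\begin{theorem}
\label{th-good}
Assume that every finite set of divisor classes on $X$ is represented by a good group $\Lambda$. Then the conclusions of the Main Theorem hold for $X\to Y$.
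\end{theorem}

\begin{proof}
We choose a good group $\Lambda$ which contains a canonical divisor $\kappa$ and represents the classes required by Proposition~\ref{prop-model} for $X$, $\Xm'$ and $\Xm''$. By Lemma~\ref{le-can}, the results of Section~\ref{one} apply to $Z\coloneqq Z_\Lambda$.

Let $\theta\in\Theta(\Xm')$ lie on no wall. Since $\Xm'$ is minimal, $\varphi_*\kappa$ is nef over $Y$ and all $b_i(\kappa)$ are nonnegative. Hence $\theta+t\kappa\in\Theta(\Xm')$ for all $t\ge0$. For large $t$ these points lie in a single chamber $C'$, and $\kappa\in\overline{C'}$. In the same way, we obtain a chamber $C''$ which meets $\Theta(\Xm'')$ and satisfies $\kappa\in\overline{C''}$. Finally, let $C$ be any chamber meeting $\Theta(X)$.

By Proposition~\ref{prop-model}, the varieties $Z^C$, $Z^{C'}$ and $Z^{C''}$ are nonempty and smooth, with quotient stacks $X$, $\Xm'$ and $\Xm''$. We apply Theorem~\ref{th-git} to the pairs $(C,C')$ and $(C'',C')$.
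\end{proof}

It remains to produce good groups from global presentations.

\begin{lemma}
\label{le-global}
Assume that $R_\Lambda(X)\cong P/(f_1,\ldots,f_c)$, where $P$ is the $\Lambda$-graded coordinate ring of a smooth affine $H$-variety, the $f_i$ are homogeneous, and $\dim R_\Lambda(X)=\dim P-c$. If $\Lambda$ represents $\pi^*L$ for an ample line bundle $L$ on $Y$, then $\Lambda$ is good.
\end{lemma}

\begin{proof}
We choose sections $t_0,\ldots,t_k$ of a power of $L$ such that the sets $Y_{t_i}$ are affine and cover $Y$. Their pullbacks are elements of $R_\Lambda(X)$ of a common degree, and the part of $Z_\Lambda$ over $Y_{t_i}$ is $\Spec R_\Lambda(X)_{t_i}$. We lift the $t_i$ to elements of $P$ of the same degree. Let $U\subseteq\Spec P$ be the open subset where these lifts do not all vanish. They define an invariant affine morphism $U\to\Pb^k$, and $Z_\Lambda$ is the zero scheme of $f_1,\ldots,f_c$ in $U$. We regard $(f_1,\ldots,f_c)$ as an invariant section of a sum of trivial line bundles twisted by characters.
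\end{proof}

\begin{proof}[Proof of the Main Theorem in case (a)]
Let $\Rm(X)=\C[x_1,\ldots,x_n]/(f_1,\ldots,f_c)$ be the given presentation of the Cox ring. We choose $\Lambda$ such that $\Lambda\to\Cl(X)$ is surjective and denote the kernel by $\Lambda_0$. By the construction of the Cox ring (cf.~\cite[Section~1.4]{adhl}), we have $R_\Lambda(X)\cong\bigoplus_{D\in\Lambda}\Rm(X)_{[D]}$. We set
\begin{align*}
P\coloneqq\bigoplus_{D\in\Lambda}\C[x_1,\ldots,x_n]_{[D]}\text{.}
\end{align*}
Lifting the degrees of the $x_i$ to $\Lambda$, we see that $P$ is a polynomial ring in $n$ variables over $\C[\Lambda_0]$. Lifts of the $f_i$ generate the kernel of $P\to R_\Lambda(X)$. As $n-c=\dim X+\rk\Cl(X)$, we have
\begin{align*}
\dim P-c=\dim X+\rk\Lambda=\dim R_\Lambda(X)\text{.}
\end{align*}
By Lemma~\ref{le-global}, the group $\Lambda$ is good. It represents every class, so Theorem~\ref{th-good} applies.
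\end{proof}

\section{Extension to torus actions of complexity one}
\label{three}

We now assume that a torus $T$ with character lattice $M$ acts on the smooth variety $X$ with complexity one. The group $\Cl(X)$ need not be finitely generated. Let $\Sigma$ be the smooth projective curve with function field $\C(X)^T$. There is an invariant open subset
\begin{align*}
X^\circ\cong\Sigma^\circ\times T
\end{align*}
with $\Sigma^\circ\subseteq\Sigma$ open and affine. We denote by $\mathcal{P}$ the finite set of prime divisors contained in $X\setminus X^\circ$, and by $\Lambda$ the group they generate.

For $D\in\mathcal{P}$, the restriction of $\ord_D$ to $\C(\Sigma)$ is either trivial or equal to $l_D\ord_c$ for some $c\in\Sigma$ and $l_D\ge1$. In the first case we call $D$ \emph{horizontal}. In the second case we say that $D$ \emph{lies over} $c$ and write $D\mapsto c$. After shrinking $\Sigma^\circ$, no element of $\mathcal{P}$ lies over a point of $\Sigma^\circ$. This remains true under further shrinking. Since $\Pic(X^\circ)=\Pic(\Sigma^\circ)$, we can also arrange that $\Lambda$ represents any given finite set of divisor classes.

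Let $I\subseteq\Sigma$ be the set of points over which some element of $\mathcal{P}$ lies. We set $\Sigma'\coloneqq\Sigma^\circ\cup I$ and
\begin{align*}
B\coloneqq\bigoplus_{b\in\Z^I}\Gamma\Big(\Sigma',\Om\Big(\sum_{c\in I}b_c\,c\Big)\Big)\text{.}
\end{align*}
We denote by $z_c\in B$ the canonical section of $\Om(c)$, and by $x_D\in R_\Lambda(X)$ the canonical section of $\Om_X(D)$. The following presentation is a variant of the one found by Hausen and S\"u\ss\ (cf.~\cite{hs}). We include the proof because $X$ is not assumed to be complete or rational.

\begin{prop}
\label{prop-pres}
There is an isomorphism of $\Lambda$-graded algebras
\begin{align*}
R_\Lambda(X)\cong\C[M]\otimes B[x_D;\ D\in\mathcal{P}]\Big/\Big(\prod_{D\mapsto c}x_D^{l_D}-z_c;\ c\in I\Big)\text{.}
\end{align*}
If $\Sigma'$ is affine or $\Sigma'\cong\Pb^1$, then $\Spec B$ is a smooth variety and the relations define a subvariety of codimension $|I|$. If $\Sigma'$ is affine, then $\Spec R_\Lambda(X)$ is smooth.
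\end{prop}

\begin{proof}
A character $u\in M$ defines a unit on $X^\circ$, and hence a unit of $R_\Lambda(X)$ of degree $-\dv(u)$. The homogeneous components of $R_\Lambda(X)$ are $T$-stable subspaces of $\Om(\Sigma^\circ)\otimes\C[M]$. We obtain $R_\Lambda(X)=\C[M]\otimes R_\Lambda(X)^T$.

Let $a=\sum a_DD\in\Lambda$. The component $R_\Lambda(X)^T_a$ consists of those $g\in\Om(\Sigma^\circ)$ with $\ord_D(g)+a_D\ge0$ for all $D\in\mathcal{P}$. It vanishes if $a_D<0$ for some horizontal $D$. Otherwise it is equal to $B_b$, where
\begin{align*}
b_c\coloneqq\min_{D\mapsto c}\lfloor a_D/l_D\rfloor\text{.}
\end{align*}
We embed $B$ into $R_\Lambda(X)^T$ by placing $B_b$ in degree $\sum_c b_c\sum_{D\mapsto c}l_DD$. Then $z_c=\prod_{D\mapsto c}x_D^{l_D}$. We set $r_D\coloneqq a_D-l_Db_c$ for $D\mapsto c$, and $r_D\coloneqq a_D$ for horizontal $D$. Then
\begin{align*}
R_\Lambda(X)^T_a=B_b\cdot\prod_{D\in\mathcal{P}}x_D^{r_D}\text{.}
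\end{align*}
The vector $b$ is characterized by the conditions that all $r_D$ are nonnegative and that for every $c\in I$ there is some $D\mapsto c$ with $r_D<l_D$. Hence $R_\Lambda(X)^T$ is a free $B$-module, with basis the monomials which are not divisible by any of the products $\prod_{D\mapsto c}x_D^{l_D}$. These monomials also span the quotient of $B[x_D;\ D\in\mathcal{P}]$ by the stated relations. This proves the presentation.

If $\Sigma'$ is affine, then $\Spec B$ is a $(\C^*)^I$-torsor over $\Sigma'$. If $\Sigma'\cong\Pb^1$, then $I\ne\emptyset$ and $\Spec B\cong\C^2\times(\C^*)^{|I|-1}$. The relations involve disjoint sets of the variables $x_D$, so they have codimension $|I|$ in every fiber over $\Spec B$.

Finally, let $\Sigma'$ be affine. At a point of $\Spec B$ at most one $z_c$ vanishes, and its differential is nonzero there. If $z_c\ne0$ at a point of $\Spec R_\Lambda(X)$, then the relation for $c$ has a nonzero partial derivative with respect to a variable $x_D$ which occurs in no other relation. Thus the differentials of the relations are linearly independent everywhere.
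\end{proof}

\begin{proof}[Proof of the Main Theorem in case (b)]
First let $\Sigma\cong\Pb^1$. Given finitely many divisor classes, we choose $\Sigma^\circ$ such that $\Lambda$ represents them as well as the pullback of an ample class on $Y$. Then $\Lambda$ is good by Proposition~\ref{prop-pres} and Lemma~\ref{le-global}, and Theorem~\ref{th-good} applies.

Now let $\Sigma$ have positive genus. A rational map from a smooth variety to $\Sigma$ is a morphism, because $\Sigma$ embeds into its Jacobian. We obtain a morphism $X\to\Sigma$. For every model $[V/A]$ we likewise obtain an $A$-invariant morphism $V\to\Sigma$, which descends to $X'$. A minimal model over $Y$ is therefore also a minimal model over $Y\times\Sigma$. We may thus replace $Y$ by $Y\times\Sigma$ and assume that $X\to\Sigma$ factors through $Y$.

Again we let $\Lambda$ represent the given classes and $\pi^*L$ for an ample line bundle $L$ on $Y$. Let $Y_0$ and $X_0$ be the preimages of a nonempty affine open subset of $\Sigma$. Proposition~\ref{prop-pres}, applied to $X_0$, shows that
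\begin{align*}
R_0\coloneqq\bigoplus_{D\in\Lambda}\Gamma(X_0,\Om_X(D))
\end{align*}
is the coordinate ring of a smooth affine variety. Here each element of $\mathcal{P}$ which does not meet $X_0$ only contributes an invertible variable. The set $Y_0$ is covered by affine open subsets $(Y_0)_t$, where $t$ is a section over $Y_0$ of a power of $L$. The part of $Z_\Lambda$ over such a subset is $\Spec(R_0)_t$. Hence $Z_\Lambda$ is a smooth variety. It is affine over $Y$, so $\Lambda$ is good, with $U=Z_\Lambda$ and $E=0$. We conclude by Theorem~\ref{th-good}.
\end{proof}

\begin{proof}[Proof of Corollary A]
Let $X\to Y$ be any equivariant projective resolution. Such a resolution exists by functorial resolution of singularities. By Remark~\ref{rem-neg}, every projective crepant resolution of $Y$ is a minimal model of $X$ over $Y$, so case (b) applies.
\end{proof}

\section{Examples}
\label{four}

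The first two examples illustrate the role of the two steps in Section~\ref{one}. In both we have $H=\C^*$, with chambers $C_+=\Q_{>0}$ and $C_-=\Q_{<0}$.

\begin{example}
\label{ex-sing}
Let $U\coloneqq\C^8$, with coordinates $x_1,\ldots,x_5$ of weight $1$ and $y_1,y_2,y_3$ of weight $-1$, and let
\begin{align*}
s\coloneqq x_1x_2+x_3x_4+x_5^2\text{.}
\end{align*}
Then $\kappa=0$. The quotient $X\coloneqq Z^{C_+}/H$ is the total space of $\Om(-1)^{\oplus3}$ over a smooth quadric threefold, and it has a torus action of complexity one. Its flop $Z^{C_-}/H$ is a bundle of quadric cones over $\Pb^2$. This variety is singular, so it has sheaves with nonzero self-extensions in infinitely many degrees, and it is not derived equivalent to $X$. On the other hand, the fiber coordinate $p$ has weight $-2$, so $N^{C_+}=N|_{U^{C_+}}$. By Proposition~\ref{prop-phases}, we have $\Db(X)\cong\Dm(N^{C_-})$. It is this category which is carried through further flops.
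\end{example}

\begin{example}
\label{ex-extra}
Let $U\coloneqq\C^4$, with coordinates $x_1,x_2$ of weight $1$ and $y_1,y_2$ of weight $-2$, and let $s\coloneqq x_1y_1+x_2y_2$. Then $\kappa=1$, and $Z^{C_+}/H$ is the total space of $\Om_{\Pb^1}(-3)$. The coordinate $p$ has weight $1$, so $N^{C_+}$ is defined by $(x_1,x_2,p)\ne0$. The critical locus in this phase is the disjoint union of $Z^{C_+}$ and the orbit $\{x=y=0,\ p\ne0\}$. The second factor in Proposition~\ref{prop-split} is the category of graded factorizations of a nondegenerate quadratic form in four variables. In particular, it is not zero.
\end{example}

\begin{example}
Let $Y$ be a normal quasiprojective equivariant embedding of the spherical homogeneous space $\SL(d)/\SL(d-1)$ with $d\ge3$. An equivariant projective resolution $X\to Y$ is again such an embedding. By \cite[Example~4.2]{ga}, its Cox ring has the form
\begin{align*}
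\C[x_1,\ldots,x_d,y_1,\ldots,y_d,w_1,\ldots,w_k]\Big/\Big(\sum_{j=1}^d x_jy_j-w_1^{a_1}\cdots w_k^{a_k}\Big)\text{.}
\end{align*}
By case (a), all projective crepant resolutions of $Y$ are derived equivalent.
\end{example}

Our last family of examples consists of quotient singularities.

\begin{proof}[Proof of Corollary B]
Let $\Gamma_0$ be the kernel of the projection $\Gamma\to(\C^*)^{n-2}$. Then $\Gamma_0\subseteq\SL(2)$, and $A\coloneqq\Gamma/\Gamma_0$ is abelian. Let $S$ be the minimal resolution of $\C^2/\Gamma_0$. The variety $V\coloneqq S\times\C^{n-2}$ is the $\Gamma_0$-Hilbert scheme of $\C^n$, and the group $\Gamma$ acts on it through $A$.

The universal family defines an equivalence $\Db(V)\cong\Db_{\Gamma_0}(\C^n)$ (cf.~\cite{bkr}). As in \cite[Section~4]{iu}, we note that this family is $\Gamma$-invariant. It therefore also defines a functor $\Db_A(V)\to\Db_\Gamma(\C^n)$. This functor and its adjoint commute with the forgetful functors, which detect isomorphisms. Hence the unit and the counit are isomorphisms, and we obtain
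\begin{align*}
\Db([V/A])\cong\Db_\Gamma(\C^n)\text{.}
\end{align*}

The group $A$ acts faithfully on $V$ and preserves a volume form, so it acts freely in codimension one. Thus $[V/A]$ is an abelian orbifold, and $V/A\to Y\coloneqq\C^n/\Gamma$ is projective, birational and crepant. The center of $\GL(2)\times(\C^*)^{n-2}$ is a torus of dimension $n-1$ which acts on $V/A$ with finite kernel. Let $X\to V/A$ be an equivariant projective resolution. Then $X$ has a torus action of complexity one. The Gorenstein quotient $Y$ has canonical singularities, so $[V/A]$ is a minimal model of $X$ over $Y$. By Remark~\ref{rem-neg}, the same is true of $X''$. Case (b) of the Main Theorem gives $\Db(X'')\cong\Db([V/A])$.
\end{proof}

\section{Comparison with earlier approaches}
\label{five}

When $Z$ is smooth, we may take $E=0$. Theorem~\ref{th-git} is then a direct consequence of \cite{hl15} or \cite{bfk}. This covers toric varieties. It also covers the curves of positive genus in Section~\ref{three}, where the situation is toroidal as in \cite{ka05}. The new part of case (b) concerns rational varieties, where the map to $\Sigma\cong\Pb^1$ need not be a morphism and $Z$ can be singular.

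For singular $Z$, the window theorems of Halpern-Leistner (cf.~\cite{hl15,hl20}) and of Chidambaram and Favero (cf.~\cite{cf}) compare the categories of the two quotients at a single wall. They impose conditions on the weights of the equations along the fixed locus. Example~\ref{ex-sing} shows that some such condition is necessary for an equivalence. Theorem~\ref{th-git} has no condition of this kind, because it says nothing about the quotients between $C$ and $C'$.

Passing to the Landau--Ginzburg model in order to compare complete intersections is a well-established idea (cf.~\cite{se,sh,hw,fk}). Toda uses phases of the same kind to define his Donaldson--Thomas categories (cf.~\cite{to}). Proposition~\ref{prop-phases} is an instance of this method. In the applications to toric complete intersections, one identifies the category of a phase with that of the complete intersection by means of the equality $N^C=N|_{U^C}$, which holds when the degrees of the equations are nef. Example~\ref{ex-extra} shows that this identification can fail otherwise, even if the quotient is smooth. Proposition~\ref{prop-split} and the argument following it replace the identification by a direct factor. This is what allows the relations of the Cox ring to have arbitrary degrees.

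\begin{thebibliography}{ADHL15}

\bibitem[ADHL15]{adhl}
I.~Arzhantsev, U.~Derenthal, J.~Hausen, and A.~Laface, \emph{Cox rings}, Cambridge Studies in Advanced Mathematics, vol.~144, Cambridge University Press, 2015.

\bibitem[BFK19]{bfk}
M.~Ballard, D.~Favero, and L.~Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. \textbf{746} (2019), 235--303.

\bibitem[BO95]{bo95}
A.~Bondal and D.~Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem[BO02]{bo02}
A.~Bondal and D.~Orlov, \emph{Derived categories of coherent sheaves}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), vol.~II, 47--56.

\bibitem[Bri02]{br}
T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. \textbf{147} (2002), 613--632.

\bibitem[BKR01]{bkr}
T.~Bridgeland, A.~King, and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), 535--554.

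\bibitem[CF21]{cf}
N.~K. Chidambaram and D.~Favero, \emph{Windows for cdgas}, Adv. Math. \textbf{379} (2021).

\bibitem[FK17]{fk}
D.~Favero and T.~L. Kelly, \emph{Proof of a conjecture of Batyrev and Nill}, Amer. J. Math. \textbf{139} (2017), 1493--1520.

\bibitem[Gag14]{ga}
G.~Gagliardi, \emph{The Cox ring of a spherical embedding}, J. Algebra \textbf{397} (2014), 548--569.

\bibitem[HL15]{hl15}
D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem[HL20]{hl20}
D.~Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem[HS10]{hs}
J.~Hausen and H.~S\"u\ss, \emph{The Cox ring of an algebraic variety with torus action}, Adv. Math. \textbf{225} (2010), 977--1012.

\bibitem[HW12]{hw}
M.~Herbst and J.~Walcher, \emph{On the unipotence of autoequivalences of toric complete intersection Calabi--Yau categories}, Math. Ann. \textbf{353} (2012), 783--802.

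\bibitem[Hir17]{hi}
Y.~Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. \textbf{153} (2017), 973--1007.

\bibitem[HK00]{hk}
Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. \textbf{48} (2000), 331--348.

\bibitem[IU15]{iu}
A.~Ishii and K.~Ueda, \emph{The special McKay correspondence and exceptional collections}, Tohoku Math. J. \textbf{67} (2015), 585--609.

\bibitem[Isi13]{is}
M.~U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013), no.~12, 2787--2808.

\bibitem[Kal08]{kal}
D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. \textbf{17} (2008), 1968--2004.

\bibitem[Kaw02]{ka02}
Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

\bibitem[Kaw05]{ka05}
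Y.~Kawamata, \emph{Log crepant birational maps and derived categories}, J. Math. Sci. Univ. Tokyo \textbf{12} (2005), 211--231.

\bibitem[KM98]{km}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

\bibitem[Seg11]{se}
E.~Segal, \emph{Equivalences between GIT quotients of Landau--Ginzburg B-models}, Comm. Math. Phys. \textbf{304} (2011), 411--432.

\bibitem[Shi12]{sh}
I.~Shipman, \emph{A geometric approach to Orlov's theorem}, Compos. Math. \textbf{148} (2012), 1365--1389.

\bibitem[Tod24]{to}
Y.~Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Mathematics, vol.~2350, Springer, 2024.

\end{thebibliography}

\end{document}
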